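\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}
\usepackage{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}^1}
\newcommand{\G}{\mathcal{G}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[A weighted identity and Griffith cracks]{A weighted biharmonic identity and the structure of Griffith cracks in the plane}
\author{Claude}
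\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the analogue of the Mumford--Shah conjecture for every isolated connected component of a crack minimizing the Griffith energy of planar isotropic elasticity. Such a component is locally a finite union of $C^1$ arcs, which either meet in threes at $120^\circ$ or end at a tip. At a tip the crack has a tangent and the stress is asymptotically of pure mode~I. Earlier results left open an exceptional set of dimension less than one.

The proof rests on a monotonicity formula for the Airy function, which replaces Bonnet's formula from the scalar theory. It comes from the method of weighted integral identities that Mayboroda and Maz'ya developed for the polyharmonic Wiener test.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In 1989 Mumford and Shah \cite{MS} conjectured that the discontinuity set $K$ of a planar minimizer of $\int|\nabla u|^2\,dx+\HH(K)$ is locally a finite union of $C^1$ arcs, which end freely or meet in threes at equal angles. By the theorems of David and of Ambrosio, Fusco and Pallara (see \cite{David}, \cite{AFP}), $K$ is an arc near almost every one of its points. These theorems do not describe $K$ near the remaining points.

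In 1996 Bonnet \cite{Bonnet} found a tool for that purpose. If $u$ is harmonic outside a connected set $K$ and satisfies the Neumann condition on it, then
\begin{equation}\label{bonnet}
r\mapsto \frac1r\int_{B_r(x)\setminus K}|\nabla u|^2\,dy\quad\mbox{is nondecreasing}.
\end{equation}
He deduced that an isolated component of $K$ is locally a finite union of arcs. The existence of a tangent at a free end was proved about twenty years later, by Andersson and Mikayelyan \cite{AM} and by De Lellis, Focardi and Ghinassi \cite{DFG}.

In the variational theory of brittle fracture \cite{FM}, the scalar functional describes antiplane shear only. In-plane deformations are governed by the Griffith energy
\begin{equation}\label{energy}
\G(u,K;B)=\int_{B\setminus K}W(e(u))\,dx+\HH(K\cap B),\qquad W(e)=\lambda(\tr e)^2+2\mu|e|^2,
\end{equation}
where $u$ takes values in $\RR^2$, $e(u)$ is its symmetric gradient, $\mu>0$ and $\lambda+\mu>0$. Minimizers with a closed crack exist \cite{CFI}, \cite{CC}, but much less is known about them. The maximum principle is lost, Korn's inequality is not available in the complement of an unknown set, and the harmonic conjugate of $u$ gives way to a solution of a fourth order equation.

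Babadjian, Iurlano and Lemenant \cite{BIL} proved that an isolated component of $K$ is a $C^{1,\alpha}$ curve outside a closed set of zero length. Labourie and Lemenant \cite{LL} showed that for connected cracks this set has dimension less than one. Friedrich, Labourie and Stinson \cite{FLS} obtained partial regularity of this kind without assuming connectedness. To our knowledge no substitute for \eqref{bonnet} has been available, and even for a connected crack it was not known whether the exceptional set is countable.

{\it We extend both Bonnet's theorem and the theorem on the tangent at a tip to the Griffith energy.}

Let $\Omega\subset\RR^2$ be open. A {\it pair} $(u,K)$ consists of a relatively closed set $K\subset\Omega$ and a field $u\in H^1_{\rm loc}(\Omega\setminus K;\RR^2)$, with locally finite energy in $\Omega$. It is a {\it minimizer} if $\G(u,K;B)\le\G(u',K';B)$ for every disc $B\Subset\Omega$ and every pair $(u',K')$ that agrees with $(u,K)$ outside a compact subset of $B$. An {\it isolated component} of $K$ is a connected component that is relatively open in $K$ and has more than one point. We write
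\[
\sigma=\lambda(\tr e(u))I+2\mu e(u),\qquad \gamma=\frac{\lambda+2\mu}{4\mu(\lambda+\mu)},\qquad \cof H=(\tr H)I-H .
\]

\begin{theorem}\label{main}
Let $(u,K)$ be a minimizer and let $\Gamma$ be an isolated component of $K$. Then every $x\in\Gamma$ has a neighborhood in which $K$ is one of the following:
\begin{enumerate}
\item[(i)] a $C^\infty$ arc passing through $x$;
\item[(ii)] three $C^{1,\alpha}$ arcs meeting at $x$ at angles of $120^\circ$;
\item[(iii)] one $C^1$ arc of finite total curvature ending at $x$.
\end{enumerate}
Here $\alpha=\alpha(\lambda,\mu)>0$. In {\rm (ii)} and {\rm (iii)} the stated regularity holds up to $x$, and the arcs are $C^\infty$ away from $x$.

In case {\rm (iii)}, let $(\rho,\theta)$, $0\le\theta\le2\pi$, be polar coordinates in which the tangent half-line is $\theta=0$. Then, for one choice of the sign,
\begin{equation}\label{modeI}
r^{1/2}\sigma(x+r\,\cdot\,)\longrightarrow\pm\frac{2}{3\sqrt{\pi\gamma}}\,\cof\nabla^2\Bigl(\rho^{3/2}\sin^3\frac\theta2\Bigr)\quad\mbox{in }L^2_{\rm loc}(\RR^2)\mbox{ as }r\to0.
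\end{equation}
\end{theorem}

\begin{corollary}\label{cor}
Let $(u,K)$ be a minimizer. Assume that $K$ has no isolated points and that its components form a locally finite family in $\Omega$. Then $K$ is locally a finite union of $C^1$ arcs, which end at tips or meet in threes at $120^\circ$, and $e(u)\in L^{4,\infty}_{\rm loc}(\Omega)$.
\end{corollary}

We add some comments on these statements. The field in \eqref{modeI} is the mode~I field of fracture mechanics. Thus the principle of local symmetry \cite{GS}, which requires the mode~II stress intensity factor to vanish, holds at these tips with no a priori smoothness of the crack. Both signs are possible because \eqref{energy} is even in $u$.

None of our competitors increases the number of components of the crack. Theorem~\ref{main} therefore applies also to minimizers among cracks with at most a given number of components, the class used in \cite{Ch}, and there it describes the whole crack inside $\Omega$, apart from isolated points. For unconstrained minimizers we do not prove that components cannot accumulate. Corollary~\ref{cor} reduces the full conjecture to that question.

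Let us turn to the method. In \cite{MM1}, \cite{MM2} Mayboroda and Maz'ya multiply the polyharmonic equation by the solution times a power of $|x|$ and pass to logarithmic coordinates. For the right power the result is a sum of squares plus a nonnegative form on the sphere with a finite dimensional kernel. A sufficiently massive complement of the domain makes this form coercive, and iteration then gives decay.

We apply this scheme to the Airy function, with the weight $|x|^{-1}$. The angular form has the symbol
\begin{equation}\label{symbol}
\bigl(k^2-\tfrac14\bigr)\bigl(k^2-\tfrac94\bigr).
\end{equation}
It is negative at $k=\pm1$, so in a general planar domain this weight gives no positivity. A connected crack, however, meets every small circle centered on it, and the Airy function has a double zero at each point of intersection. One may then expand in half-integer frequencies, on which \eqref{symbol} is nonnegative. The kernel consists of the two crack tip modes, and a second branch of the crack makes the form coercive.

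The sharp growth exponent $3/2$ for such biharmonic functions was obtained by energy methods by Kondrat'ev, Kop\'a\v cek, Lekveishvili and Oleinik \cite{KKLO}. It was used for connected cracks by Babadjian, Chambolle and Lemenant \cite{BCL}. What we exploit is the remainder in the identity, which forces homogeneity and is integrable over all scales.

Two more ingredients are needed. The first is a comparison of the crack with an arbitrary connected set, which we prove by duality, without a Korn inequality in the cracked domain. The second is the fact that the mode~I stress vanishes on the crack. This makes the curvature near a tip quadratically small, so that the remainder just mentioned controls the total curvature.

\section{The Airy function of a connected crack}\label{sAiry}

We first fix the notation. The letters $C,c$ stand for positive constants which depend only on $\lambda,\mu$ unless the context shows otherwise. The symmetrized tensor product is denoted by $\odot$. A {\it continuum} is a compact connected set. Continua of finite length are arcwise connected, and length is lower semicontinuous under Hausdorff convergence of continua (Go\l\k{a}b's theorem); see \cite[Chapter~3]{Fal}. We also use the following elementary fact. If $E$ is connected, $B$ is a disc, $E\cap\overline B$ is compact and $E\not\subset\overline B$, then every component of $E\cap\overline B$ meets $\partial B$.

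From now on $(u,K)$ and $\Gamma$ are as in Theorem~\ref{main}. Fix $x_0\in\Gamma$ and choose $R$ such that
\[
\overline{B_{2R}(x_0)}\subset\Omega,\qquad K\cap\overline{B_R(x_0)}\subset\Gamma,\qquad \Gamma\not\subset\overline{B_R(x_0)}.
\]
Every component of $K\cap\overline{B_R(x_0)}$ reaches $\partial B_R(x_0)$. Those meeting $B_{R/2}(x_0)$ have length at least $R/2$, so there are finitely many of them. Let $\Lambda$ be the one containing $x_0$. Then there is a disc $U_0\subset B_{R/2}(x_0)$ centered at $x_0$ with
\[
K\cap U_0=\Lambda\cap U_0 .
\]
We call $B_r(x)$ {\it admissible} if $x\in K$ and $\overline{B_{2r}(x)}\subset U_0$.

Every circle of radius $\rho\le R/2$ centered at $x\in\Lambda$ meets $\Lambda$. Hence, for $g\in H^1$ vanishing near $\Lambda$ and almost every such $\rho$,
\begin{equation}\label{circ}
\int_{\partial B_\rho(x)}g^2\le C\rho^2\int_{\partial B_\rho(x)}|\nabla g|^2 .
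\end{equation}
The next lemma is known (cf.\ \cite{BCL}, \cite{BIL}); we include a proof. Since $K$ has zero area, we regard $\sigma$ as an element of $L^2_{\rm loc}(\Omega)$.

\begin{lemma}\label{airy}
There is $w\in H^2(B_{2R}(x_0))$ such that $\sigma=\cof\nabla^2w$ and $\Delta^2w=0$ outside $K$. It is an $H^2$-limit of smooth functions vanishing near $\Lambda$, and
\begin{equation}\label{poin}
\int_{B_r(x)}\bigl(r^{-4}w^2+r^{-2}|\nabla w|^2\bigr)\le C\int_{B_r(x)}|\nabla^2w|^2,\qquad x\in\Lambda,\quad r\le R/2 .
\end{equation}
\end{lemma}

\begin{proof}
Put $B=B_{2R}(x_0)$. By minimality, $\int\sigma:e(z)=0$ whenever $z\in H^1_{\rm loc}(\Omega\setminus K)$ vanishes outside $\overline B$ and $e(z)\in L^2$. In particular $\dv\sigma=0$ in $B$, so $\sigma=\cof\nabla^2w$ with $w\in H^2(B)$. Outside $K$ the field $u$ solves the Lam\'e system, and so $\Delta w=\tr\sigma$ is harmonic there.

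Let $Y$ consist of the functions in $H^1(B)$ that are constant near $\Lambda$. Suppose that $f\in H^1(B)$ and $\nabla f\perp\nabla Y$ in $L^2$. Then $f$ is harmonic in $B\setminus\Lambda$ and has zero normal derivative on $\partial B$. Its flux through any Jordan curve in $B\setminus\Lambda$ is zero, because $\Lambda$ lies on one side of the curve. Hence $f$ has a single-valued conjugate $\psi$ in $B\setminus\Lambda$ that vanishes on $\partial B$. Taking $z=(\psi,0)$ and $z=(0,\psi)$, we get $\int\nabla\partial_iw\cdot\nabla f=0$ for $i=1,2$.

It follows that each $\partial_iw$ is an $H^1$-limit of elements of $Y$. Their values on $\Lambda$ are bounded, by \eqref{circ}. After subtracting a linear function from $w$, we obtain from \eqref{circ} the bound for $\nabla w$ in \eqref{poin}.

By Sobolev's inequality, the oscillation of $w$ on $B_r(x)$, $x\in\Lambda$, is now at most $Cr\|\nabla^2w\|_{L^2(B_r(x))}$. The continuum $\Lambda$ is covered by at most $C\HH(\Lambda)/r$ such discs with bounded overlap. Thus the oscillation of $w$ on $\Lambda$ is $O(r^{1/2})$ for all small $r$. Subtracting a constant, we have $w=0$ on $\Lambda$, and \eqref{poin} follows.

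Finally, let $\chi_r$ equal $1$ near $\Lambda$, vanish outside the $r$-neighborhood of $\Lambda$, and satisfy $|\nabla^k\chi_r|\le Cr^{-k}$ for $k\le2$. By \eqref{poin} and a covering, $\|\chi_rw\|_{H^2}\to0$ as $r\to0$. Mollifying $(1-\chi_r)w$ gives the approximation.
\end{proof}

Inverting Hooke's law, we find
\begin{equation}\label{hooke}
e(u)=\gamma\,\Delta w\,I-\frac1{2\mu}\nabla^2w,\qquad W(e(u))=\gamma(\Delta w)^2-\frac1\mu\det\nabla^2w .
\end{equation}
We shall work with the quantities
\[
\omega(x,r)=\frac1r\int_{B_r(x)}|\nabla^2w|^2,\qquad \ell(x,r)=\HH\bigl(K\cap\overline{B_r(x)}\bigr),\qquad N(x,r)=\#\bigl(K\cap\partial B_r(x)\bigr).
\]
If $B_r(x)$ is admissible and $0<\rho<\rho'\le2r$, then $N(x,\rho)\ge1$ and
\begin{equation}\label{basic}
\omega(x,\rho')\le C,\qquad \ell(x,\rho')-\ell(x,\rho)\ge\int_\rho^{\rho'}N(x,s)\,ds .
\end{equation}
The first bound follows by replacing the crack in $B_{\rho'}(x)$ with the boundary circle and $u$ with $0$. The second is the coarea inequality.

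\section{The weighted identity and the monotonicity formula}\label{sMono}

\subsection{Poincar\'e-type inequalities on the circle}

For $f\in H^2(S^1)$ let
\[
P(f)=\int_0^{2\pi}\Bigl(f''^2-\frac52f'^2+\frac9{16}f^2\Bigr)\,d\theta .
\]
A {\it double zero} of $f$ is a point at which $f=f'=0$. Let $Z$ be the span of
\begin{equation}\label{modes}
\phi_1=\sin\frac\theta2-\frac13\sin\frac{3\theta}2=\frac43\sin^3\frac\theta2,\qquad
\phi_2=\cos\frac\theta2-\cos\frac{3\theta}2=4\sin^2\frac\theta2\cos\frac\theta2,
\end{equation}
where $0\le\theta\le2\pi$. On $S^1$ these functions are $C^1$ and piecewise smooth. The factorized expressions show that $\theta=0$ is the only double zero of a nonzero element of $Z$.

\begin{lemma}\label{angular}
If $f\in H^2(S^1)$ has a double zero at $0$, then $P(f)\ge c\dist_{H^2}(f,Z)^2$. If $f$ has two double zeros at distance at least $1/4$ from each other, then $P(f)\ge c\|f\|_{H^2}^2$.
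\end{lemma}

\begin{proof}
Extend $f$ from $[0,2\pi]$ by $f(\theta+2\pi)=-f(\theta)$. Because of the double zero, the extension belongs to $H^2_{\rm loc}(\RR)$. Writing it as $\sum_{k\in\ZZ+1/2}f_ke^{ik\theta}$, we have
\[
P(f)=2\pi\sum_{k\in\ZZ+1/2}\Bigl(k^2-\frac14\Bigr)\Bigl(k^2-\frac94\Bigr)|f_k|^2\ge c\,\|f-f^0\|^2_{H^2(0,2\pi)},
\]
where $f^0$ is the sum of the four terms with $|k|\le3/2$. In particular $|f^0(0)|+|(f^0)'(0)|\le CP(f)^{1/2}$. In the four dimensional space of such sums, $Z$ is the common kernel of these two functionals. This proves the first claim.

For the second, place one double zero at $0$ and the other at $\theta_0\in[1/4,2\pi-1/4]$. We have $\|\phi\|_{H^2}\le C(|\phi(\theta_0)|+|\phi'(\theta_0)|)$ for $\phi\in Z$, uniformly in $\theta_0$. Apply this to the element of $Z$ nearest to $f$.
\end{proof}

\subsection{The monotonicity formula}

Let $B_r(x)$ be admissible. Identify $\RR^2$ with $\mathbb C$ and define $v$ by
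\begin{equation}\label{defv}
w(x+e^{t+i\theta})=e^{3t/2}v(t,\theta),\qquad t<\log 2r .
\end{equation}
By the approximation in Lemma~\ref{airy}, for almost every $t$ the function $v(t,\cdot)$ belongs to $H^2(S^1)$ and has a double zero at every $\theta$ such that $x+e^{t+i\theta}\in K$. With norms taken in $L^2(S^1)$, put $a_0=\|v\|^2$, $a_1=\|v_t\|^2$, $a_2=\|v_\theta\|^2$, and
\begin{align}
M&=\tfrac34a_0+\tfrac14a_0'-a_0''-\tfrac12a_0'''+3a_1+2a_1'+a_2+a_2',\label{defM}\\
D&=\|v_{tt}\|^2+2\|v_{t\theta}\|^2+\tfrac12\|v_t\|^2+P(v(t,\cdot)).\label{defD}
\end{align}
A priori $M$ is a distribution in $t$. Every term of $D$ is nonnegative, by Lemma~\ref{angular}.

\begin{theorem}\label{mono}
We have $M'=D$, so that $M$ is a nondecreasing function. The limit $\Theta(x)=M(-\infty)$ is finite and nonnegative; in particular, $D$ is integrable near $-\infty$. Moreover,
\begin{equation}\label{equiv}
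c\,\omega(x,\rho)\le M(\log\rho)\le C\,\omega(x,2\rho)\quad\mbox{and}\quad \omega(x,\rho)\le C\,\omega(x,r),\qquad \rho\le r .
\end{equation}
\end{theorem}

\begin{proof}
Take $x=0$. In the coordinates \eqref{defv} we have $\Delta^2w=e^{-5t/2}\LL v$, where
\begin{align*}
\LL&=\bigl((\partial_t+\tfrac32)^2+\partial_\theta^2\bigr)\bigl((\partial_t-\tfrac12)^2+\partial_\theta^2\bigr)\\
&=\partial_t^4+2\partial_t^3-\tfrac12\partial_t^2-\tfrac32\partial_t+2(\partial_t^2+\partial_t)\partial_\theta^2+\bigl(\partial_\theta^2+\tfrac14\bigr)\bigl(\partial_\theta^2+\tfrac94\bigr).
\end{align*}
For any smooth $v$ the scalar products in $L^2(S^1)$ satisfy
\begin{gather*}
\langle v,v_t\rangle=\tfrac12a_0',\qquad \langle v,v_{tt}\rangle=\tfrac12a_0''-a_1,\qquad \langle v,v_{ttt}\rangle=\tfrac12a_0'''-\tfrac32a_1',\\
\langle v,v_{tttt}\rangle=\tfrac12a_0''''-2a_1''+\|v_{tt}\|^2,\\
\langle v,v_{t\theta\theta}\rangle=-\tfrac12a_2',\qquad \langle v,v_{tt\theta\theta}\rangle=-\tfrac12a_2''+\|v_{t\theta}\|^2 .
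\end{gather*}
Hence $\langle v,\LL v\rangle=D-M'$. For $g\in C_0^\infty(-\infty,\log2r)$ this gives the weighted identity
\begin{equation}\label{identity}
\int\Delta w\;\Delta\Bigl(\frac{g(\log|y|)}{|y|}\,w\Bigr)\,dy=\int gD\,dt-\langle M',g\rangle .
\end{equation}
Both sides are continuous in $H^2$, so \eqref{identity} holds for the Airy function. For that function the left-hand side vanishes, by Lemma~\ref{airy}. Thus $M'=D$.

Let $I$ be an interval of length $\log2$, and let $\|v\|_I$ be the norm in $H^2(I\times S^1)$. Let $g\ge0$ be a translate of a fixed test function, supported in $I$, with $\int g=1$. In \eqref{defM} write $a_0'=2\langle v,v_t\rangle$ and $a_2'=2\langle v_\theta,v_{t\theta}\rangle$, and move all remaining derivatives onto $g$. Since $\int_ID\le C\|v\|_I^2$, we get
\begin{equation}\label{avg}
\Bigl|\int gM-\int g\,\bigl(\tfrac34a_0+a_2\bigr)\Bigr|\le C\|v\|_I\Bigl(\int_ID\Bigr)^{1/2}.
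\end{equation}
Next, $\|v_{\theta\theta}\|^2\le P(v)+\frac52a_2$. Together with Poincar\'e's inequality in $t$, this gives $\|v\|_I^2\le C\int g(a_0+a_2)+C\int_ID$. Therefore
\begin{equation}\label{two}
c\|v\|_I^2-C\int_ID\le\int gM\le C\|v\|_I^2 .
\end{equation}

By \eqref{poin} and \eqref{basic}, $\|v\|_I^2\le C\omega(x,e^{\sup I})\le C$. So $M$ is bounded below and $D$ is integrable near $-\infty$. Sending $I$ to $-\infty$ in \eqref{two}, we see that $\Theta(x)\ge0$. Then $\int_ID\le M(\sup I)$, and \eqref{two} yields
\begin{equation}\label{three}
c\,M(\inf I)\le\|v\|_I^2\le C\,M(\sup I).
\end{equation}
The left inequality gives $M(\log\rho)\le C\omega(x,2\rho)$. The right one, summed over the dyadic annuli in $B_\rho(x)$, gives $\omega(x,\rho)\le CM(\log\rho)$. The last estimate in \eqref{equiv} follows from these two when $\rho\le r/2$, and is trivial otherwise.
\end{proof}

We call $\Theta(x)$ the {\it density} at $x$.

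\begin{proposition}\label{blow}
Every sequence $t_j\to-\infty$ has a subsequence along which $v(t+t_j,\theta)$ converges strongly in $H^2_{\rm loc}(\RR\times S^1)$ to $\phi(\theta-\theta_0)$, for some $\phi\in Z$ and $\theta_0\in S^1$. If $\Theta(x)>0$, then $\phi\ne0$, and the sets $e^{-t_j}(K-x)$ converge locally in the Hausdorff sense to the ray $\theta=\theta_0$.
\end{proposition}

\begin{proof}
The translates $v_j$ are bounded in $H^2_{\rm loc}$, and the corresponding functions $D$ tend to $0$ in $L^1_{\rm loc}$. So a subsequence converges in $H^1_{\rm loc}$ to a function $v_\infty(\theta)$, and $\partial_t^2v_j$, $\partial_t\partial_\theta v_j$ tend to $0$ in $L^2_{\rm loc}$.

Let $\Pi_k$ be the projection onto the integer frequencies of modulus greater than $k$. Since $Z\subset H^{9/4}(S^1)$, Lemma~\ref{angular} gives
\[
\|\Pi_kf\|_{H^2}\le Ck^{-1/4}\|f\|_{H^2}+CP(f)^{1/2}
\]
for every $f$ with a double zero. Hence $\partial_\theta^2v_j$ converges strongly as well. Along a further subsequence, $v_j(t,\cdot)\to v_\infty$ in $H^2(S^1)$ for almost every $t$. Thus $v_\infty$ has a double zero $\theta_0$ and $P(v_\infty)=0$, that is, $v_\infty=\phi(\cdot-\theta_0)$ with $\phi\in Z$. By \eqref{avg}, $\Theta(x)=\frac34\|\phi\|^2+\|\phi'\|^2$.

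Suppose that $\phi\neq0$ and that points of the rescaled sets accumulate at a point $y$ off the ray. The function $w_\infty=\rho^{3/2}v_\infty$ is smooth near $y$. By strong convergence it satisfies \eqref{poin} on small discs centered at $y$, so $w_\infty(y)=0$ and $\nabla w_\infty(y)=0$. This is a second double zero of $\phi$, which is impossible. On the other hand, every point of the ray is a limit point, because every small circle about $x$ meets $K$.
\end{proof}

\section{Comparison of the crack with connected sets}\label{sComp}

\subsection{The comparison inequality}

We use a theorem of Moreau \cite{Mor}: if a symmetric tensor distribution on an open set $U$ annihilates all symmetric divergence-free fields in $C_0^\infty(U)$, then it equals $e(z)$ for some vector distribution $z$. If it belongs to $L^2_{\rm loc}(U)$, then $z\in H^1_{\rm loc}(U)$, by Korn's inequality on discs.

\begin{proposition}\label{compare}
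Let $B=B_r(x)$ be admissible, and let $\Lambda'$ be a continuum with $\Lambda'\setminus\overline B=\Lambda\setminus\overline B$. Then
\[
\ell(x,r)\le\HH(\Lambda'\cap\overline B)+Cr\,\omega(x,2r).
\]
\end{proposition}

\begin{proof}
Put $U=\RR^2\setminus\Lambda'$ and $\A=B_{2r}(x)\setminus\overline B$. In $\A$ the sets $K$, $\Lambda$ and $\Lambda'$ coincide. Take $\chi\in C_0^\infty(B_{2r}(x))$ equal to $1$ near $\overline B$, with $|\nabla^k\chi|\le Cr^{-k}$ for $k\le 2$. Then $u\odot\nabla\chi\in L^2_{\rm loc}(U)$.

Let $\Sigma\in C_0^\infty(U)$ be symmetric and divergence-free, and write $\Sigma=\cof\nabla^2\varphi$ with $\varphi\in C^\infty(\RR^2)$. Since $\Lambda'$ is connected, $\varphi$ equals a single affine function near $\Lambda'$, and we may take this function to be zero. The field
\[
S=\chi\Sigma-\cof\nabla^2(\chi\varphi)=-\cof\bigl(2\nabla\chi\odot\nabla\varphi+\varphi\nabla^2\chi\bigr)
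\]
is symmetric, has compact support in $\A\setminus K$, and satisfies $\dv S=\Sigma\nabla\chi$. Applying \eqref{circ} to $\varphi$ and $\nabla\varphi$ on the circles that make up $\A$, we get $\|S\|_{L^2}\le C\|\Sigma\|_{L^2(\A)}$. Hence
\[
\Bigl|\int(u\odot\nabla\chi):\Sigma\Bigr|=\Bigl|\int e(u):S\Bigr|\le C\|e(u)\|_{L^2(\A)}\|\Sigma\|_{L^2(\A)}.
\]
By the Hahn--Banach theorem there is a symmetric field $\xi$, vanishing outside $\A$, such that $\|\xi\|_{L^2}\le C\|e(u)\|_{L^2(\A)}$ and $u\odot\nabla\chi-\xi$ annihilates every such $\Sigma$. Therefore $u\odot\nabla\chi-\xi=e(z)$ with $z\in H^1_{\rm loc}(U)$. On the connected set $\RR^2\setminus\overline{B_R(x_0)}$ the field $z$ is an infinitesimal rigid motion. Subtracting it, we may assume that $z=0$ there.

Now let $K'=(K\setminus\overline B)\cup\Lambda'$ and $u'=(1-\chi)u+z$. This pair agrees with $(u,K)$ outside $\overline{B_R(x_0)}$, and $e(u')=(1-\chi)e(u)-\xi$. Its elastic energy exceeds that of $u$ by at most $Cr\omega(x,2r)$. The claim follows from minimality.
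\end{proof}

\begin{corollary}\label{comps}
Let $B=B_r(x)$ be admissible. For every continuum $E$ with $K\cap\partial B\subset E\subset\overline B$,
\begin{equation}\label{cE}
\ell(x,r)\le\HH(E)+Cr\,\omega(x,2r).
\end{equation}
If $N(x,r)\le3$ and $K\cap\overline B$ is disconnected, then
\begin{equation}\label{cD}
\ell(x,r)\le r\,(N(x,r)-1)+Cr\,\omega(x,2r).
\end{equation}
Finally,
\begin{equation}\label{cL}
\frac{\ell(x,\rho)}\rho\le\frac{\ell(x,r)}r+C\int_\rho^r\omega(x,2s)\,\frac{ds}s,\qquad 0<\rho\le r .
\end{equation}
\end{corollary}

\begin{proof}
The set $\Lambda'=(\Lambda\setminus B)\cup E$ is compact. A locally constant function on it is constant on $E$. Giving it the same value on $K\cap\overline B$, we obtain a locally constant function on $\Lambda$, which must be constant. So $\Lambda'$ is connected, and \eqref{cE} follows.

Under the hypothesis of \eqref{cD}, some component of $K\cap\overline B$ meets $\partial B$ in exactly one point $a$. Let $E$ be the union of the radii ending at the other points of $K\cap\partial B$. Then $(\Lambda\setminus B)\cup E$ is still connected: in the preceding argument, give the function its value at $a$ on that component.

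Applying \eqref{cE} to a union of radii, we get $\ell(x,s)\le sN(x,s)+Cs\,\omega(x,2s)$. Also $d\ell\ge N\,ds$, by \eqref{basic}. Thus $d(\ell/s)\ge-C\omega(x,2s)\,ds/s$, which is \eqref{cL}.
\end{proof}

\subsection{Decay of the energy}

\begin{lemma}\label{decay}
There are $\eps_1>0$ and $\alpha\in(0,1)$ with the following property. If $B_r(x)$ is admissible and $\omega(x,r)\le\eps_1$, then
\[
N(x,\rho)\ge2\quad\mbox{for }\rho\le r/2,\qquad \omega(x,\rho)\le C(\rho/r)^{2\alpha}\omega(x,r)\quad\mbox{for }\rho\le r.
\]
\end{lemma}

\begin{proof}
Let $\rho\le r/2$. By \eqref{equiv}, $\omega(x,2\rho)\le C\eps_1$. If $K\cap\partial B_\rho(x)$ were contained in an arc of length $\rho/2$, then \eqref{cE} would give $\rho\le\ell(x,\rho)\le\rho/2+C\eps_1\rho$, which is false for small $\eps_1$. So this set has two points at angular distance at least $1/4$.

The second part of Lemma~\ref{angular} now gives $\|v\|_I^2\le C\int_ID$ whenever $\sup I\le\log(r/2)$. By \eqref{three},
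\[
M(t-\log2)\le C\bigl(M(t)-M(t-\log2)\bigr),\qquad t\le\log(r/2).
\]
Hence $M(t-\log2)\le\frac C{C+1}M(t)$. We iterate this and use \eqref{equiv}.
\end{proof}

\subsection{Regularity at flat points}

Regularity under a flatness assumption is known \cite{BIL}, \cite{FLS}. We need a quantitative form of it, which follows quickly from the above. The geometric reasoning here and in Section~\ref{sZero} is the usual one for almost minimal curves (cf.\ \cite{Morgan}, \cite{Bonnet}).

\begin{proposition}\label{flat}
There is $\eps_2>0$ with the following property. Let $B_r(x)$ be admissible and $\eps\le\eps_2$. Suppose that $\omega(x,r)\le\eps$ and that $K\cap B_r(x)$ lies within distance $\eps r$ of a line $T$. Then in $B_{r/100}(x)$ the set $K$ is a $C^\infty$ graph over $T$, with slope at most $C\sqrt\eps$, and its unit tangent satisfies
\begin{equation}\label{holder}
|\tau(y)-\tau(y')|\le C\,\omega(x,r)^{1/2}\bigl(|y-y'|/r\bigr)^\alpha .
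\end{equation}
The function $w$ is smooth up to $K$ from each side, and the curvature $\varkappa$ of $K$ satisfies
\begin{equation}\label{curv}
|\varkappa|=\gamma\,\bigl|(\Delta w)_+^2-(\Delta w)_-^2\bigr| ,
\end{equation}
where $\pm$ denote the two traces. After the rescaling $w\mapsto r^{-3/2}w(x+r\,\cdot)$, the derivatives of order $k$ of the graph and of $w$ are bounded in $B_{1/200}(0)$ by constants depending only on $k,\lambda,\mu$.
\end{proposition}

\begin{proof}
Let $y\in K\cap B_{r/2}(x)$ and $\rho\le r/4$. Lemma~\ref{decay}, applied in $B_{r/2}(y)$, gives $N(y,\rho)\ge2$ and $\omega(y,2\rho)\le C\beta(\rho)^2$, where
\[
\beta(\rho)=\omega(x,r)^{1/2}(\rho/r)^\alpha .
\]
In \eqref{cE} for the disc $B_{r/4}(y)$, take as $E$ the diameter parallel to $T$ together with two boundary arcs of length $C\eps r$. Using \eqref{cL} and \eqref{basic}, we obtain
\[
2\rho\le\int_0^\rho N(y,s)\,ds\le\ell(y,\rho)\le(2+C\eps)\rho .
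\]
So for some $s\in(\rho/2,\rho)$ the set $K\cap\partial B_s(y)$ consists of two points $a,b$. By \eqref{cD}, $K\cap\overline{B_s(y)}$ is connected. By \eqref{cE}, its length is at most $|a-b|+C\beta(s)^2s$. It therefore contains an arc from $a$ to $b$ within Hausdorff distance $C\beta(s)s$ of the chord $[a,b]$, and the rest of it has length at most $C\beta(s)^2s$. It also contains the center $y$. Consequently, for every $\rho\le r/8$ there is a line $T(y,\rho)$ through $y$ such that, in $B_\rho(y)$, each of $K$ and $T(y,\rho)$ lies within $C\beta(\rho)\rho$ of the other.

The angle between $T(y,\rho)$ and $T(y,\rho/2)$ is at most $C\beta(\rho)$. So these lines converge to a line $T_y$, at an angle at most $C\sqrt\eps$ from $T$. For $y,y'\in K\cap B_{r/50}(x)$, the lines $T_y$, $T_{y'}$ and the chord $[y,y']$ make angles at most $C\beta(|y-y'|)$ with each other. Thus $K\cap B_{r/50}(x)$ lies in a graph over $T$ with small slope. It has no gaps in $B_{r/100}(x)$, since small circles about an end point of a gap would meet $K$ only once. This proves that $K$ is a $C^{1,\alpha}$ graph and gives \eqref{holder}.

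The rest is the standard bootstrap (see \cite[Chapter~7]{AFP} for the scalar case). By Korn's inequality and the Schauder estimates for the traction problem, $u$ is $C^{1,\alpha}$ up to the graph from each side. Variation of the graph shows that its weak curvature equals, up to sign, the jump of $W(e(u))$. So the graph is $C^{2,\alpha}$, and iteration with the estimates of \cite{ADN} gives all higher derivatives, with uniform bounds. On $K$ we have $w=0$ and $\nabla w=0$, hence $\det\nabla^2w=0$. Now \eqref{hooke} yields \eqref{curv}.
\end{proof}

\section{Points of zero density}\label{sZero}

\begin{proposition}\label{zero}
If $\Theta(x_0)=0$, then alternative {\rm (i)} or {\rm (ii)} of Theorem~\ref{main} holds at $x_0$.
\end{proposition}

\begin{proof}
Take $x_0=0$ and omit it from the notation. By \eqref{equiv} and Lemma~\ref{decay}, $\omega(r)=O(r^{2\alpha})$ and $N(r)\ge2$ for small $r$. By \eqref{cL}, $\ell(r)/r$ has a finite limit $n\ge2$ as $r\to0$. Moreover, \eqref{cE} and \eqref{basic} give
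\[
N(r)\ge n-o(1),\qquad \int_0^rN(s)\,ds\le(n+o(1))\,r .
\]
Hence $n$ is an integer, and $N(r)=n$ on a set of radii that has density one at $0$.

Let $r_j\to0$. Multiplying the $r_j$ by factors tending to $1$, we may assume that $N(r_j)=n$. Along a subsequence, the sets $E_j=r_j^{-1}K\cap\overline{B_1(0)}$ converge to a compact set $E$, and their $n$ points on the unit circle converge to $q_1,\dots,q_n$. By \eqref{cE}, no continuum in $\overline{B_1(0)}$ containing the $q_i$ has length less than $n$. Two radii at an angle smaller than $120^\circ$ can be replaced with a shorter connected set containing their end points and the center. So either $n=3$ and the $q_i$ form an equilateral triangle, or $n=2$. In the latter case comparison with the chord shows that $q_1=-q_2$.

By \eqref{cD}, $E_j$ is connected for large $j$. By Go\l\k{a}b's theorem, $E$ is a continuum of length at most $n$ containing the $q_i$. In both cases the shortest such continuum is unique, so $E$ is the union of the $n$ radii.

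If $n=2$, Proposition~\ref{flat} gives (i). Let $n=3$. We have shown that for all small $r$ the set $r^{-1}K\cap\overline{B_1(0)}$ is close to three radii at equal angles. So Proposition~\ref{flat} applies in $B_{|y|/2}(y)$ for all $y\in K\setminus\{0\}$ near $0$, with $T$ the radial line and $\omega(y,|y|/2)=O(|y|^{2\alpha})$. Thus $K\setminus\{0\}$ consists near $0$ of smooth curves transversal to the circles about $0$, and there are three of them. By \eqref{holder}, the tangent of each varies by $O(\rho^\alpha)$ in the annulus $\rho\le|y|\le2\rho$. Summing over dyadic $\rho$ and using \eqref{holder} again, we see that the arcs are $C^{1,\alpha}$ up to $0$. Their tangents at $0$ form the set $E$, which proves (ii).
\end{proof}

\section{Points of positive density}\label{sTip}

Throughout this section $x_0=0$ and $\Theta(0)>0$. The functions $v$ and $D$ are those associated with the origin.

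\subsection{The scheme of the proof}

The Hessians of the limits $\rho^{3/2}\phi(\theta-\theta_0)$ in Proposition~\ref{blow} are uniformly bounded for $1/2\le\rho\le2$. By strong convergence,
\[
\limsup_{K\ni y\to0}\omega(y,\eta|y|)\le C\eta,\qquad 0<\eta<1/2 .
\]
By the same proposition, $K\cap B_{\eta|y|}(y)$ lies within distance $o(|y|)$ of the radial line. So, for a fixed small $\eta$, Proposition~\ref{flat} applies in $B_{\eta|y|}(y)$ for all $y\in K\setminus\{0\}$ near $0$. Since $K\cap\partial B_\rho(0)$ has diameter $o(\rho)$, it is a single point for small $\rho$. Therefore, near the origin,
\[
K=\{0\}\cup\{e^{t+i\vt(t)}:\ t<t_0\}
\]
with a smooth function $\vt$. All derivatives of $\vt$ are bounded, and its oscillation on $[t-1,t]$ tends to $0$ as $t\to-\infty$. Hence all its derivatives tend to $0$.

By Proposition~\ref{flat} and interior estimates, the function
\[
V(t,\theta)=v(t,\vt(t)+\theta),\qquad t<t_0,\quad 0\le\theta\le2\pi,
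\]
is bounded together with all its derivatives. It satisfies $V=V_\theta=0$ at $\theta=0$ and $\theta=2\pi$. By Proposition~\ref{blow}, every limit of $V(\cdot+t_j,\cdot)$ with $t_j\to-\infty$ has the form $\kappa_1\phi_1+\kappa_2\phi_2$, and the convergence holds locally with all derivatives.

It remains to identify these limits and to exclude a slow spiral. A conservation law will show that each limit is a pure mode, and a second variation will rule out $\phi_2$. The integrability of $D$ will then give that of $\vt'$.

\subsection{The conservation law}

By \eqref{hooke}, near the origin and outside $K$,
\begin{equation}\label{kolosov}
u=\gamma F-\frac1{2\mu}\nabla w,\qquad F\mbox{ holomorphic},\quad \operatorname{Re}F'=\Delta w ,
\end{equation}
where vectors are written as complex numbers. Since $|F''|=|\nabla\Delta w|\le C|y|^{-3/2}$, we have $|\nabla u|=O(|y|^{-1/2})$. In particular $\nabla u\in L^2$, and we may deform $(u,K)$ by the flow of a smooth field $X$ supported near $0$. This gives
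\[
\int\bigl(W(e(u))\dv X-2\sigma:(\nabla u\nabla X)\bigr)\,dy+\int_K\tau\cdot\partial_\tau X\,d\HH=0 .
\]
Take $X=\chi(|y|)X_0$, with $X_0$ a constant vector and $\chi$ constant near $0$. We obtain, for every small $\rho$,
\begin{equation}\label{J}
J(\rho)+\tau(\rho)=0,\qquad J(\rho)=\int_{\partial B_\rho(0)}\bigl(W(e(u))\,\nu-2(\nabla u)^T\sigma\nu\bigr)\,d\HH .
\end{equation}
Here $\nu=e^{i\theta}$, and $\tau(\rho)$ is the outward unit tangent of $K$ at its point on the circle. The vector $J$ is the classical $J$-integral \cite{BR}.

We have $\nabla^2w\,\sigma=(\det\nabla^2w)I$ and $\sigma\nu=-i\rho^{-1}\partial_\theta\nabla w$. Hence \eqref{hooke} and \eqref{kolosov} give
\begin{equation}\label{J2}
J(\rho)=\gamma\int_{\vt}^{\vt+2\pi}\Bigl(\rho\,(\Delta w)^2e^{i\theta}+2i\,\overline{F'}\,\partial_\theta\nabla w\Bigr)\,d\theta .
\end{equation}
Adding a constant to $F'$ does not change the integral, and $\partial_\theta\operatorname{Im}F'=\rho\,\partial_\rho\Delta w$. So $J$ is a bounded quadratic expression in the derivatives of $v$ of order at most three.

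Let us evaluate it for $\vt=0$ and $w=\rho^{3/2}(\kappa_1\phi_1+\kappa_2\phi_2)$. With $\kappa=\kappa_2+i\kappa_1$, we have on the unit circle
\[
F'=2\kappa e^{-i\theta/2},\qquad \nabla w=\kappa e^{i\theta/2}+\tfrac12\bar\kappa e^{3i\theta/2}-\bigl(\kappa+\tfrac12\bar\kappa\bigr)e^{-i\theta/2}.
\]
The two terms in the integral \eqref{J2} equal $2\pi\kappa^2$ and $-4\pi|\kappa|^2-2\pi\bar\kappa^2$. Thus
\[
J=-4\pi\gamma\,(\kappa_1^2+\kappa_2^2-2i\kappa_1\kappa_2).
\]
For the actual crack, $e^{-i\vt}\tau=1+O(|\vt'|)$. We conclude from \eqref{J} that, for bounded $\kappa_1,\kappa_2$ and any unit interval $I$ near $-\infty$,
\begin{multline}\label{J3}
\bigl|4\pi\gamma(\kappa_1^2+\kappa_2^2)-1\bigr|+|\kappa_1\kappa_2|\\
\le C\|V-\kappa_1\phi_1-\kappa_2\phi_2\|_{C^3(I\times[0,2\pi])}+C\|\vt'\|_{C^2(I)} .
\end{multline}
In particular, every limit of the translates of $V$ is $\pm(4\pi\gamma)^{-1/2}\phi_1$ or $\pm(4\pi\gamma)^{-1/2}\phi_2$.

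\subsection{Instability of the second mode}

The instability of mode~II is known from the analysis of kinking \cite{AL}, \cite{CFM}. We give a direct proof, with a perturbation supported away from the tip.

\begin{lemma}\label{unstable}
The functions $\pm(4\pi\gamma)^{-1/2}\phi_2$ are not limits of translates of $V$.
\end{lemma}

\begin{proof}
Let $K_0$ be the positive $y_1$-axis and let $w_0=\frac b2\rho^{3/2}\phi_2$, where $\gamma b^2=1/\pi$. Let $u_0$ be the displacement given by \eqref{kolosov} and $\sigma_0$ its stress. Then $\Delta w_0=b\rho^{-1/2}\cos\frac\theta2$. On the upper and lower sides of $K_0$ the only nonzero entry of $\sigma_0$ is $(\sigma_0)_{11}=\pm by_1^{-1/2}$. The functions $\partial_2\Delta w_0$, $\partial_1^2w_0$, $\partial_1\partial_2w_0$ and $\partial_1^2\partial_2w_0$ vanish on both sides. By \eqref{hooke}, the two traces of $W(e(u_0))$ agree, and both traces of $\partial_2W(e(u_0))$ are zero.

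Let $h\in C_0^\infty(0,\infty)$. Let $z$ be a field that is smooth up to $K_0$ from each side and vanishes near $0$ and near infinity. Extend $u_0$ and $z$ smoothly across $K_0$ from each side near the support of $h$. Let $K_\eps$ be the graph of $\eps h$, and put $u_\eps=u_0+\eps z$ outside $K_\eps$, using on each side the corresponding extension. Since $\int\sigma_0:e(z)=0$, Taylor's formula in the region between $K_0$ and $K_\eps$ shows that the energy changes by $\eps^2Q+O(|\eps|^3)$, where
\begin{equation}\label{Q}
Q=\int W(e(z))\,dy-2b\int_0^\infty hy_1^{-1/2}\bigl(\partial_1z_1^++\partial_1z_1^-\bigr)\,dy_1+\frac12\int_0^\infty h'^2\,dy_1 .
\end{equation}

To choose $z$, put $\psi=\frac b\pi y_2\theta$ for $0\le\theta\le2\pi$. This function is homogeneous of degree one, so $\det\nabla^2\psi=0$, and $\Delta\psi=\frac{2b}{\pi\rho}\cos\theta$. With $t=\log\rho$, the corresponding displacement \eqref{kolosov} is
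\[
z^0=\frac{2\gamma b}\pi(t+i\theta)-\frac1{2\mu}\nabla\psi=\frac{2\gamma b}\pi\,t+\zeta(\theta),
\]
with $\zeta$ smooth on $[0,2\pi]$. It satisfies
\[
W(e(z^0))=\frac{4\gamma b^2\cos^2\theta}{\pi^2\rho^2},\qquad (\partial_1z^0_1)^\pm=\frac{2\gamma b}{\pi y_1}.
\]
Take a nonzero $k_0\in C_0^\infty(\RR)$ with $\int k_0=0$, and let $k(t)=k_0(t/L)$ with $L$ large. Set
\[
h=y_1^{1/2}k(\log y_1),\qquad z=\frac{2\gamma b}\pi\int_{-\infty}^tk(s)\,ds+k(t)\zeta(\theta).
\]
Then $z$ vanishes near $0$ and near infinity, and $\nabla z=k\nabla z^0+O(|k'|/\rho)$. As $L\to\infty$, \eqref{Q} becomes
\[
Q=\Bigl(\frac{4\gamma b^2}\pi-\frac{8\gamma b^2}\pi+\frac18\Bigr)\int k^2\,dt+O(1)=\Bigl(\frac18-\frac4{\pi^2}\Bigr)L\int k_0^2\,dt+O(1).
\]
Fix $L$ such that $Q<0$, and then $\eps$ such that $(u_\eps,K_\eps)$ has smaller energy than $(u_0,K_0)$.

We can write $K_\eps=\Phi(K_0)$ and $u_\eps\circ\Phi=u_0+z'$. Here $\Phi$ is a diffeomorphism, $z'$ is smooth up to each side of $K_0$, and both $\Phi-{\rm id}$ and $z'$ are supported inside an annulus $\A$ centered at $0$. Suppose that $V(\cdot+t_j,\cdot)\to\frac b2\phi_2$. Let $(u_j,K_j)$ be the minimizer obtained from $(e^{-t_j/2}u(e^{t_j}\cdot),e^{-t_j}K)$ by rotation through $-\vt(t_j)$. The maps
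\[
\Psi_j(e^{t+i\theta})=e^{t+i(\theta+\vt(t+t_j)-\vt(t_j))}
\]
preserve $\A$, take $K_0$ to $K_j$, and tend smoothly to the identity on $\overline\A$. By \eqref{kolosov}, after subtracting infinitesimal rigid motions we have $u_j\circ\Psi_j\to u_0$ in $C^1$ on $\A\setminus K_0$, up to the boundary. So for large $j$ the competitor
\[
\bigl((u_j\circ\Psi_j+z')\circ\Phi^{-1}\circ\Psi_j^{-1},\ \Psi_j(K_\eps)\bigr)
\]
has smaller energy than $(u_j,K_j)$, a contradiction.
\end{proof}

Only two possible limits remain, and $V(t,\cdot)$ depends continuously on $t$. Hence, for one choice of the sign,
\begin{equation}\label{limit}
V(t,\cdot)\longrightarrow\pm(4\pi\gamma)^{-1/2}\phi_1\quad\mbox{as }t\to-\infty .
\end{equation}

\subsection{The total curvature}

\begin{lemma}\label{tangent}
The function $\vt'$ is integrable near $-\infty$, and $K$ has finite total curvature near the origin.
\end{lemma}

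\begin{proof}
For large $j$ let $I_j=[-j-1,-j]$, $I_j^*=[-j-2,-j+1]$, and
\[
d_j=\int_{I_j^*}D\,dt,\qquad m_j=\max_{I_j^*}|\vt'|,\qquad \delta_j=d_j^{1/2}+m_j^{3/4}.
\]
Then $m_j\to0$, and $\sum d_j<\infty$ by Theorem~\ref{mono}.

Lemma~\ref{angular} gives $\dist_{L^2}(V(t,\cdot),Z)^2\le CD(t)$. Since $V_t=v_t+\vt'v_\theta$, we also have $\|V_t\|^2\le C(D+\vt'^2)$. So there is $V_j=\kappa_{1,j}\phi_1+\kappa_{2,j}\phi_2$, independent of $t$, such that
\[
\|V-V_j\|_{L^2(I_j^*\times(0,2\pi))}\le C\delta_j .
\]
As all derivatives of $\vt$ are bounded, interpolation gives $\|\vt'\|_{C^4(I_j^*)}\le Cm_j^{3/4}$. The equation for $V$ is obtained from $\LL v=0$ by replacing $\partial_t$ with $\partial_t-\vt'\partial_\theta$. Since $V$ has bounded derivatives and $\LL V_j=0$, the norm of $\LL(V-V_j)$ in $H^1(I_j^*\times(0,2\pi))$ is at most $C\delta_j$. The function $V-V_j$ has zero Dirichlet data at $\theta=0$ and $\theta=2\pi$. The local $H^5$ estimate for the Dirichlet problem \cite{ADN} and Sobolev's inequality give
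\[
\|V-V_j\|_{C^3(I_j\times[0,2\pi])}\le C\delta_j .
\]

By \eqref{limit}, $|\kappa_{1,j}|\ge c$ for large $j$. Then \eqref{J3} yields $|\kappa_{2,j}|\le C\delta_j$. Now $\Delta(\rho^{3/2}\phi_1)=2\rho^{-1/2}\sin\frac\theta2$ vanishes on both sides of the ray. Hence $e^{t/2}|(\Delta w)_\pm|\le C\delta_j$ on $K$ for $t\in I_j$, and by \eqref{curv}
\begin{equation}\label{quad}
e^t|\varkappa|\le C\delta_j^2\le C\bigl(d_j+m_j^{3/2}\bigr),\qquad t\in I_j .
\end{equation}

The tangent of $K$ has argument $\vt+q$, where $q=\arctan\vt'$, and the element of length is $e^t(1+\vt'^2)^{1/2}dt$. Since $|\vt'-q|\le|\vt'|^3$, \eqref{quad} gives $|q'+q|\le C(d_j+m_j^{3/2})$ on $I_j$. As $q$ is bounded, $q(t)=\int_{-\infty}^te^{s-t}(q'+q)(s)\,ds$. Therefore
\[
m_j\le C\sum_{i\ge j-1}e^{j-i}\bigl(d_i+m_i^{3/2}\bigr).
\]
Recall that $m_i^{1/2}\to0$. So, for large $j_0$, the bounded sequence $m=(m_j)_{j\ge j_0}$ satisfies $m\le f+\mathcal Tm$, where $f\in\ell^1$ and $\mathcal T$ is a positive operator of norm at most $1/2$ on both $\ell^\infty$ and $\ell^1$. Iterating, we get $m\le\sum_{k\ge0}\mathcal T^kf\in\ell^1$. This proves the first claim. The second follows by summing \eqref{quad}.
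\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The point $x_0\in\Gamma$ was arbitrary. If $\Theta(x_0)=0$, we apply Proposition~\ref{zero}. If $\Theta(x_0)>0$, then $\vt(t)$ has a limit as $t\to-\infty$ by Lemma~\ref{tangent}, while $\vt'(t)\to0$. So the unit tangent of $K$ extends continuously to $x_0$, and (iii) holds. By \eqref{limit}, \eqref{modes} and Proposition~\ref{blow}, the convergence \eqref{modeI} holds in $L^2_{\rm loc}(\RR^2\setminus\{0\})$. The bound $\omega\le C$ extends it to $L^2_{\rm loc}(\RR^2)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Every component of $K$ is isolated. By Theorem~\ref{main}, the tips and triple junctions form a locally finite set, and $e(u)$ is locally bounded away from this set. Let $x$ be one of these points. We have seen that Proposition~\ref{flat} applies at all $y\in K\setminus\{x\}$ near $x$, on discs of radius comparable to $|y-x|$. Together with interior estimates and the bound $\omega\le C$, it gives $|e(u)(y)|\le C|y-x|^{-1/2}$ near $x$. Hence $e(u)\in L^{4,\infty}_{\rm loc}(\Omega)$.
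\end{proof}

\end{document}
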